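\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\down}{{\mathord\downarrow}}
\newcommand{\res}{{\restriction}}
\newcommand{\sm}{\mathsf m}
\newcommand{\sfk}{\mathsf f}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
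\newcommand{\cV}{\mathcal V}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}
\title{Rabin's tree theorem for trees of cardinality $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the forcing axiom $\PFA^+$, we prove that the monadic second order theory of all trees of cardinality at most $\aleph_1$ is decidable. Neither the height of the trees nor the range of the set variables is restricted. We decompose every such tree into homogeneous pieces of finitely many shapes and use this to complement a new class of tree automata. Some hypothesis is necessary, since the theory is undecidable under the continuum hypothesis.
\end{abstract}

\noindent\emph{Key words:} Rabin's tree theorem, monadic second order logic, uncountable trees, proper forcing.

\section{Introduction}

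Rabin's tree theorem \cite{Rab69} decides the monadic second order ($\MSO$) theory of the binary tree, and with it that of all countable trees and linear orders. Much later work asks how far beyond this tree decidability reaches. The iterations of Shelah and Stupp \cite{She75} and of Muchnik \cite{Sem84,Wal02} remove every bound on the width of the tree, but leave its height at $\omega$.

The obstacle is limit nodes. Kuske \cite{Kus08} studies infinitary iterations, in which every branch receives a node on top. Already for the binary tree, the result interprets the real line and so has an undecidable theory \cite{She75,GS82}. He regains decidability by restricting set variables to closed sets, chains, or finite unions of chains. Recent work follows the same route with Borel sets. This succeeds on the real line \cite{Man24} and fails on the tree \cite{Bor26}; see also \cite{BCMP26}.

With unrestricted set variables, there are positive results for special classes of uncountable linear orders. Among them are the ordinals below $\omega_2$ \cite{Buc73}, Aronszajn lines \cite{She75}, and modest short chains \cite{GS79}. In the introduction of \cite{She75}, Shelah conjectured that the theory of all linear orders of size at most $\aleph_1$ is decidable when $\aleph_1<2^{\aleph_0}$. We know of no counterpart of Rabin's theorem for trees with uncountably many limit nodes in arbitrary position.

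This paper provides one. We show that \emph{under $\PFA^+$, the $\MSO$-theory of the class of all trees of size at most $\aleph_1$ is decidable} (Theorem~\ref{T-main}). Here a tree may be any partial order whose principal ideals are chains. The class thus contains the countable trees of Rabin's theorem, the ordinals of B\"uchi's theorem, the linear orders of Shelah's conjecture, all Aronszajn trees, and every substructure of size $\aleph_1$ of the infinitary iteration of a pure set. On the negative side, the theory is undecidable under the continuum hypothesis, and under $\PFA^+$ the bound $\aleph_1$ is optimal.

The proof has a set-theoretic and an automata-theoretic half. The first shows that every labelled tree is put together, in the manner of a Shelah-Stupp-iteration, from homogeneous \emph{pieces}. A piece is a branch, a Cantor tree with uncountably many limit nodes, an Aronszajn tree, or an $\omega$-fold iteration of uncountable branchings with stationarily many limit nodes on top. The second half introduces automata that test which pieces occur above a node. A parity game shows that they can be complemented.

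Several tools are borrowed. Types and additive colourings are used as in \cite{She75}, and signatures for parity games as in \cite{EJ91,Wal02}. Merging runs in finitely many registers goes back to \cite{McN66}. On the set-theoretic side we use models as side conditions \cite{Tod89}, the colouring axiom of Abraham, Rubin and Shelah \cite{ARS85}, and Moore's colouring theorem for Aronszajn trees \cite{Moo06}. Classifying nodes by their position over a countable model follows \cite{IM09}, and Lemma~\ref{L-catch} adapts a stationarity argument from \cite{KLMV08}.

\section{Preliminaries}

\subsection{Trees and words}

An \emph{order tree} is a partial order in which the elements below any given element form a chain. From now on, a \emph{tree} is a nonempty set $T$ of at most $\aleph_1$ binary sequences of countable length that is closed under prefixes and under $t\mapsto t0,t1$. Its nodes usually carry letters from a finite alphabet. We write $\le$ for the prefix order, $|t|$ for the length, $s\wedge t$ for the meet, $\down X$ for the prefix closure, and $T_v=\{t\in T\mid v\le t\}$. A \emph{branch} is a sequence outside $T$ whose proper prefixes all lie in $T$. A \emph{subtree} is a prefix-closed subset. It is \emph{Aronszajn} if it is uncountable while its levels and chains are countable. Formulas on trees use the letters and the relations $x0\le y$ and $x1\le y$.

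\begin{lemma}\label{L-code}
A single first-order interpretation yields every order tree of size at most $\aleph_1$ from some labelled tree.
\end{lemma}

\begin{proof}
A linear order with an enumeration $(k_\xi)$ of length at most $\omega_1$ embeds into a lexicographically ordered antichain of $2^{<\omega_1}$: code $k_\xi$ by writing, for each $\eta\le\xi$, one of $00$, $01$, $10$ according as $k_\xi$ is smaller than, equal to, or larger than $k_\eta$.

Now enumerate the order tree as $(v_\alpha)$. For each $\alpha$, the sets $\down x\cap\down v_\alpha$ form a chain under inclusion, which we code in this way. Represent $x$ by the concatenation of the codes of $\down x\cap\down v_\alpha$, for $\alpha$ up to the first index with $x\le v_\alpha$. Label the representatives and the nodes where a factor begins. Then $x\le y$ iff the representatives agree before the last factor of $x$, and this factor is lexicographically at most the corresponding factor of $y$.
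\end{proof}

Let $x\le y$, where $y$ is a node or a branch. The word $[x,y)$ lists, for all $z$ with $x\le z<y$, the letter of $z$ and the direction from $z$ towards $y$. Its \emph{$k$-type} $h_k(x,y)$, or $h(x,y)$, is its $\MSO$-theory of quantifier depth $k$. We always take $k\ge3$.

We use the following facts from \cite{Buc73} and \cite[\S\S2--4]{She75}. The type of a well-ordered concatenation depends only on the types of the factors. The finitely many $k$-types of countable words and of words of length $\omega_1$ are computable, as are products and $\omega$-powers. Finally, let $e$ and the members of a set $L$ be types of countable words with $ee=e$, $ae=a$ and $e^\omega a=e$ for $a\in L$. Consider products $\prod_{\alpha<\omega_1}x_\alpha$ in which $x_\alpha=e$ for non-limit $\alpha$, $x_\alpha\in L$ for limit $\alpha$, and each $a\in L$ occurs stationarily often. All of them have the same computable type $\Pi(e,L)$.

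\subsection{Forcing}

$\PFA^+$ is the following statement. Given a proper forcing, $\aleph_1$ dense sets, and a name $\dot S$ for a stationary subset of $\omega_1$, some filter $G$ meets the dense sets and makes $\{\alpha\mid\exists p\in G:p\Vdash\alpha\in\dot S\}$ stationary. It is consistent relative to a supercompact cardinal \cite{Bau84}. It implies Martin's axiom, $2^{\aleph_0}=\aleph_2$ \cite{Vel92}, and (P1) and (P2) below. Statement (P3) holds in ZFC.
\begin{itemize}
\item[(P1)] For every locally constant finite colouring of the pairs from a second countable Hausdorff space of size at most $\aleph_1$, the space is a countable union of homogeneous sets \cite{ARS85,Tod89}.
\item[(P2)] For every finite colouring of an Aronszajn tree, there is an uncountable antichain whose pairwise meets have the same colour \cite[\S\S4--5]{Moo06}.
\item[(P3)] Among uncountably many disjoint finite subsets of an Aronszajn tree there are two, and hence by the Dushnik-Miller theorem infinitely many, such that nodes from different sets are incomparable \cite{BMR70}.
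\end{itemize}

Let $H_0=H(\omega_2)$ and $H_{n+1}=H((2^{|H_n|})^+)$, and let $\theta$ be regular with $(H_n)_n\in H(\theta)$. A \emph{model} is a countable elementary submodel $N$ of $H(\theta)$, equipped with a fixed well-order, that contains the objects under discussion. Put $\delta_N=N\cap\omega_1$. Choices that depend on a model are always the least ones in the well-order, so they belong to every model that contains the given one.

Three of our forcings have finite conditions that include a finite $\in$-chain of models. A model can be added on top of any condition it contains. To prove properness, we consider a countable $N^*\prec H(\chi)$, with $\chi$ large, that contains the forcing, a dense open set $\cD\in N^*$, and a condition $q\in\cD$ whose chain contains $N=N^*\cap H(\theta)$. We then find some $q'\in\cD\cap N$ compatible with $q$. The part of $q$ that lies in $N$ is written $q\cap N$.

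\subsection{Parity games}

Parity games on arbitrary arenas are determined, and each player has \emph{signatures} \cite{EJ91,Wal02}. These consist of a map $\sig$ from the player's winning positions to a well-order and of relations $\prec_\tau$, depending only on the priority of the state $\tau$ of a position, with three properties. From a winning position $\pi$ with state $\tau$, the player can force a step to a winning position $\pi'$ with $\sig(\pi')\prec_\tau\sig(\pi)$. Every infinite sequence of such steps satisfies the player's parity condition. And $\xi\prec_\tau\zeta\le\zeta'$ implies $\xi\prec_\tau\zeta'$. A player who cannot move loses.

\section{A decomposition theorem}

\emph{Throughout this section and the next, we assume $\PFA^+$.}

\subsection{Pieces}

A \emph{limit point} of $S\subseteq T$ is a node that is the supremum of a strictly increasing sequence in $S$. A \emph{block} is a nonempty meet-closed set $B$ that is either a singleton, called a \emph{fork}, or a \emph{main block} of one of three kinds.
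\begin{itemize}
\item[W:] $B$ is an uncountable chain. The branch through it is its \emph{spine}.
\item[R:] Each member has finitely many predecessors in $B$, and $B$ has uncountably many limit points.
\item[A:] $B$ and its limit points generate an Aronszajn subtree.
\end{itemize}
A \emph{skeleton} is a nonempty meet-closed set that contains none of its limit points and is partitioned into convex blocks, such that each member lies above members of only finitely many blocks. Its members are the \emph{marked} nodes, of sort $\sm$ (main) or $\sfk$ (fork). Limit points of blocks are \emph{inner}, and the other limit points are \emph{tops}. A skeleton is \emph{simple} if it consists of one main block. It is a \emph{ladder skeleton} if its main blocks have the same kind and the following holds.
\begin{itemize}
\item[(T)] For every countable $X$, the tops whose proper prefixes lie in $X$ form a countable union of sets in which any two distinct members meet in a fork.
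\end{itemize}
Without forks, (T) says that there are only countably many such tops.

\begin{definition}
A \emph{$k$-scheme} $d$ consists of the following data.
\begin{itemize}
\item A \emph{shape}: simple or ladder, a kind, for a ladder whether it has forks, and for kind W the direction of the spine at marked nodes.
\item A nonempty set of \emph{colours}, only one for kind R, and a letter for each \emph{sort}. The sorts are $\sm$, the colours, and, if the shape provides for them, $\sfk$ and top.
\item \emph{Entries} $d(\iota,j)$, which are $k$-types of nonempty countable words. The \emph{source} $\iota$ is $\rt$, a pair $(\sm,i)$ or $(\sfk,i)$ with $i\in\{0,1\}$, or a colour. The \emph{target} $j$ is $\inn$, $\sm$ or $\sfk$.
\end{itemize}
The entry $d(\iota,\inn)$ exists if $\iota=(\sm,i)$, where for kind W the direction $i$ must be that of the spine, or if $\iota$ is a colour and the kind is not R. Entries with target $\sm$ or $\sfk$ exist for the source $\rt$. In a ladder scheme they also exist for all other sources, and these are the \emph{outer} entries. An entry with source other than $\rt$ begins with the letter, and the direction if any, named by its source. Distinct colours have distinct $\inn$-entries. With $e_i=d((\sm,i),\inn)$, we require, whenever the entries exist,
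\begin{align}
d(\iota,j)\cdot d((\bar\jmath,i),j')&=d(\iota,j''),\tag{E1}\\
e_i^\omega\cdot d(a,j)&=d((\sm,i),j)\quad\text{for colours }a.\tag{E2}
\end{align}
Here $\bar\jmath=\sm$ if $j=\inn$ and $\bar\jmath=j$ otherwise, while $j''=j$ if $j'=\inn$ and $j''=j'$ otherwise. The $k$-types of words of limit length count as schemes, too.
\end{definition}

There are finitely many $k$-schemes, and they can be listed effectively. A set $Y$ is \emph{unavoidable} in a subtree $U$ if $\{|y|\mid y\in Y\cap U'\}$ is stationary for every uncountable subtree $U'\subseteq U$.

\begin{definition}
A \emph{$d$-piece at $v$} is a skeleton in $T_v$ of the shape of $d$, with a colouring of its inner limit points, such that the following holds.
\begin{enumerate}
\item The nodes of each sort carry the letter of that sort.
\item If $y$ is marked, then $h(v,y)=d(\rt,j)$, where $j$ is the sort of $y$. If $x<y$ is marked or an inner limit point, then $h(x,y)=d(\iota,j)$. Here $\iota$ is the colour of $x$, or its sort together with the direction towards $y$. The target $j$ is $\inn$ if $x$ and $y$ belong to the same block, and is the sort of $y$ otherwise.
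\item For each block $B$ of kind W or A, its limit points of any one colour are unavoidable in $\down B$.
\end{enumerate}
Its \emph{body} consists of its limit points and the nodes of $T_v$ below marked nodes. A branch $c$ through $v$ is a piece with scheme $h(v,c)$ and body $\{t\mid v\le t<c\}$. A piece is \emph{$n$-rich} if each set in (3) is the union of $n$ disjoint unavoidable sets.
\end{definition}

Blocks of kind W are always $n$-rich, since stationary sets can be split. It suffices to check (2) for the least marked node and for \emph{edges}, i.e., pairs $x<y$ with no marked node or limit point in between. The rest follows by induction on $y$: use (E1) to pass a marked node, and (E2) to pass a limit point.

A $d$-piece at $v$ is a piece at any $u\le v$. Its scheme $h(u,v)\cdot d$ is obtained by multiplying the root entries. Forgetting part of the letters or lowering $k$ turns it into a piece for a \emph{reduct} of $d$.

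Enumerate $T$ in order type at most $\omega_1$. The \emph{rank} of a top is the least $\alpha$ such that its proper prefixes are among the first $\alpha$ nodes. On a club, ranks do not depend on the enumeration.

\begin{definition}
Branches and simple pieces of kind R or A are \emph{large}. A piece for a ladder scheme without forks is large if the ranks of its tops form a stationary set. A piece for a ladder scheme with forks is large if stationarily many ordinals are the rank of uncountably many tops. The \emph{spectrum} $\Spec_k(v)$ is the set of $k$-schemes of large pieces at $v$. We write $\Spec_k(T_v,\lambda)$ to display the labelling.
\end{definition}

Consider an increasing $\omega$-sequence of marked nodes. By (E1) and the law $(xy)^\omega=x(yx)^\omega$, the type from the root to its limit is $d(\rt,\sm)e_i^\omega$, for any admissible $i$, if the sequence ends in one block. Otherwise it is $d(\rt,\sm)d((\sm,0),\sm)^\omega$. The \emph{branch types} of $d$ are the first of these for kinds R and A, the second for ladder schemes, and, for kind W, the type $d(\rt,\sm)\Pi(e_i,L)$ of a spine, where $L$ is the set of $\inn$-entries of colours.

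Let $d$ be the scheme of a large piece other than a branch. We obtain $d^\circ$ by replacing the root entries with $e_0$ if $d$ is simple, and with the entries $d((\sm,0),j)$ otherwise. By (E1), $d=h(v,s)\cdot d^\circ$ for every main node $s$.

\begin{lemma}\label{L-large}
Let $P$ be a large $d$-piece at $v$ that is not a branch.
\begin{enumerate}
\item Every sort and entry of $d$ occurs in $P$, so $P$ determines $d$. Each sort of marked nodes has a member with marked nodes above both its children.
\item There are two incomparable main nodes $s$ with $d^\circ\in\Spec_k(s)$.
\item All branch types of $d$ belong to $\Spec_k(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node \emph{heavy} if $P$ has, above it, uncountably many limit points (for simple $P$), or enough tops to be large (for a ladder). In a simple piece, there is a marked node with two heavy children above every heavy node, and all colours occur there.

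Let $P$ be a ladder piece. By normality of the club filter, discarding the tops that have a non-heavy proper prefix in $T_v$ leaves all heavy nodes heavy. So above a heavy node, uncountably many blocks begin with a heavy node. The blocks form a tree of height $\omega$. Hence one of them has uncountably many immediate successors that begin with a heavy node. It is a main block. Its part below these successors is an uncountable chain, generates an Aronszajn tree, or has uncountably many limit points, according to its kind. If $d$ has forks, (T) also gives a fork with two heavy children above every heavy node.

In both cases, above every heavy node each non-root entry occurs at a pair $x<y$ with $y$ heavy. This gives (1). Restricting $P$ to a suitable cone gives (2). For (3), a spine is a branch. Each of the other branch types is the type of $2^{\aleph_0}>|T|$ limits of marked nodes, and one of these is not a node.
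\end{proof}

We next list the large pieces that can occur inside a given one. If $d$ is the type of a branch, let $\sub(d)=\{d\}$. Otherwise $\sub(d)$ consists of $d$, its branch types, and the following schemes.
\begin{itemize}
\item[(a)] For kinds R and A, the simple scheme of a main block.
\item[(b)] For kind A and each colour $a$, the ladder scheme without forks that has the blocks of (a), the outer entries $d(\iota,\inn)$, and the letter of $a$ on its tops.
\item[(c)] If $d$ has forks, the scheme $d$ with the forks deleted.
\item[(d)] If $d$ has forks, the simple scheme of kind R whose marked nodes and limit points behave as the forks and tops of $d$.
\end{itemize}
A labelling \emph{records} a piece if it tells whether a node lies in the body, its sort, and whether it is the least node of a block.

\begin{lemma}\label{L-inside}
Let $P_0$ be a $d$-piece at $v$. Let $P$ be a large piece at $v$, for a finer labelling that records $P_0$ and for some $k'\ge k$. Suppose that the marked nodes of $P$, or all nodes of its body if $P$ is a branch, lie in the body of $P_0$. Then the reduct $d'$ of the scheme of $P$ is in $\sub(d)$. If $P$ is a ladder piece whose tops are tops of $P_0$, then $d'$ is $d$ or the scheme in (c).
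\end{lemma}

\begin{proof}
The case where $P_0$ is a branch is trivial. Otherwise a branch inside the body passes cofinally many marked nodes, so its type is a branch type of $d$.

Let $P$ not be a branch. By Lemma~\ref{L-large}(1), some node of each marked sort of $P$ is marked in $P_0$. Since the labelling records $P_0$, each marked sort of $P$ lies within one marked sort of $P_0$. Call a non-root entry of $P$ \emph{long} if its words contain the least node of a block of $P_0$. By (E1) and (E2), every $\inn$-entry is a factor of every $\inn$-entry, and every non-root entry is a factor, at a non-initial position, of every outer entry.

Suppose the $\inn$-entries are long. Then the inner limit points of $P$ are tops of $P_0$, and no marked node lies above them. So $P$ is simple of kind R. By (T), two of its limit points meet in a fork of $P_0$. Hence $d'$ is the scheme in (d).

Suppose they are not long. Then each main block of $P$ lies in one block of $P_0$, which must have the same kind. By unavoidability, it has all the colours of that block. If $P$ is simple, we get (a). If $P$ is a ladder piece without long entries, it lies in one block of $P_0$. This block is not a chain and has limit points of unbounded rank, so its kind is A. Its levels are countable, so $P$ has no forks, and we get (b).

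Finally, let the outer entries be long. Then comparable marked nodes from different blocks of $P$ lie in different blocks of $P_0$, and tops of $P$ are tops of $P_0$. If $P$ has forks, it has uncountably many tops of one rank that meet pairwise in forks of $P$. By (T) for $P_0$, the forks of $P$ are then forks of $P_0$. So $d'$ is $d$ or the scheme in (c).
\end{proof}

Let $\Gamma$ and $\Lambda$ be alphabets. Given $K$, choose $K'$ so that the $K'$-type of a word over $\Gamma$ determines the $K$-types of its expansions to $\Gamma\times\Lambda$. A $K$-scheme $\hat d$ over $\Gamma\times\Lambda$ is a \emph{lift} of a $K'$-scheme $d$ over $\Gamma$ if they have the same shape, and the letters and entries of $\hat d$ are expansions of the corresponding ones of $d$. Here colours may correspond through any relation in which each colour of either scheme has a partner.

\begin{lemma}\label{L-lift}
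If $\hat d$ is a lift of $d$ and $n$ is at least the number of colours of $\hat d$, then the body of every $n$-rich $d$-piece has an expansion that makes it a $\hat d$-piece.
\end{lemma}

\begin{proof}
Distribute the limit points of each colour over its partners, keeping all parts unavoidable. Give each sort its letter. Expand the word up to the least marked node, and each edge, to a word of the type that $\hat d$ prescribes.
\end{proof}

\subsection{Templates}

We now construct main blocks. Let $U$ be a subtree. A family $\cG$ of subsets of $U$ is \emph{dense} if two conditions hold. Every uncountable subtree of $U$ has uncountable intersection with a member of $\cG$. And for each countable $X$, countably many members cover all but countably many of the nodes of $U$ whose proper prefixes lie in $X$. A set $M$ \emph{catches} $t$ with $\cG$ if some $G\in\cG\cap M$ contains a prefix of $t$ that is not in $M$.

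\begin{lemma}\label{L-catch}
For each model $N$, there is an ultrafilter $\cU_N$ on the countable $M\prec H_0$ with $M\in N$ that contains every club from $N$. It also contains the set of those $M$ that catch $t$ with $\cG$, whenever $\cG\in N$ is dense in a subtree $U\in N$ and $t\in U\setminus N$.
\end{lemma}

\begin{proof}
We show by induction on $n$ the following, for every countable $N\prec H_{n+1}$. Given $n$ such pairs $(\cG_i,t_i)$ and a club $\cC\in N$ of countable subsets of $H_0$, some $M\in\cC\cap N$ catches each $t_i$ with $\cG_i$. This is clear for $n=0$.

Let $n>0$, and let $\cC_1\in N$ be the club of countable $M_1\prec H_n$ that contain $\cC$ and all $\cG_i$ with their subtrees. The nodes caught with $\cG_n$ by no $M_1\in\cC_1$ form a subtree $B\in N$. It is countable. Otherwise $B\cap G$ is uncountable for some $G\in\cG_n$, and any $M_1\in\cC_1$ containing $G$ catches a node of $B$.

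Let $b$ be the least prefix of $t_n$ outside $N$. If the proper prefixes of $b$ lie in a countable member of $N$, then $b\in G$ for some $G\in\cG_n\cap N$, and any $M_1\in\cC_1\cap N$ containing $G$ catches $t_n$. If not, some proper prefix of $b$ is outside $B$, and by elementarity it is caught by some $M_1\in\cC_1\cap N$. In both cases $M_1\in N$ catches $t_n$ by some $G$. Apply the induction hypothesis to $M_1$, the other pairs, and $\{M\in\cC\mid G\in M\}$. The resulting $M\subseteq M_1$ still catches $t_n$.
\end{proof}

``Almost all $M$'' refers to $\cU_N$. In a properness proof, almost all $M$ have the form $M^*\cap H_0$ for a countable $M^*\in N^*$ that contains finitely many prescribed members of $N^*$ and is elementary in a structure large enough to contain the forcing. We can then reflect $q$ to a condition $q'\in M^*$. It lies in $N$, and its models contain no node or countable ordinal outside $M$.

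For a club $C\subseteq\omega_1$, call $B\subseteq T$ \emph{$C$-sparse} if there is a map $\beta:B\to\omega_1$ such that $C\cap(\beta(s),|s|]\ne\emptyset$ for $s\in B$, and $|s'|\le\beta(s)$ for $s'<s$ in $B$. Then $B$ contains none of its limit points, and their lengths lie in $C$. Moreover $C\cap(|x|,|s|]\neq\emptyset$ whenever $x<s\in B$ and $x$ is a member or limit point of $B$.

\begin{lemma}\label{L-thin}
Let $U$ be an Aronszajn subtree of $T$, $X\subseteq U$ uncountable, and $C$ a club. There is an uncountable antichain $O\subseteq X$ whose set of pairwise meets is $C$-sparse and has all its limit points in $U$.
\end{lemma}

\begin{proof}
A condition consists of a finite antichain $F\subseteq X$, a finite set $F^-\subseteq U\setminus\down F$, a map $\beta$ witnessing that the pairwise meets of $F$ are $C$-sparse, and a chain of models. For each of its models $N$, we require that $\beta(s)<\delta_N$ implies $|s|<\delta_N$. Conditions are extended by inclusion.

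For properness, let $Y=\{t\res\delta_N\mid t\in(F\cup F^-)\setminus N\}$. Choose $\alpha_0<\alpha<\delta_N$ with $\alpha\in C$. Here $\alpha_0$ exceeds the lengths of the nodes and meets in $q\cap N$ and the $\delta_{N_0}$ of its models, and the members of $Y$ differ before $\alpha_0$. Consider conditions $q'\in\cD$ with a model $N'\ni\alpha$ such that $q'\cap N'=q\cap N$, the analogous set $Y'$ restricts bijectively onto $Y\res\alpha$, and $(F'\setminus N')\res\alpha=(F\setminus N)\res\alpha$. By elementarity, they exist with $\delta_{N'}$ arbitrarily large. By (P3), $N$ contains infinitely many of them with mutually incomparable sets $Y'$. For one of these, $Y'$ is incomparable with $Y$.

The union of $q$ and this $q'$ has at most one new meet $s$ above each node of $Y\res\alpha$, and $\alpha\le|s|<\delta_{N'}$. The meets below $s$ are shorter than $\alpha_0$, and those above it have $\beta\ge\delta_{N'}$. So putting $\beta(s)=\alpha_0$ gives a common extension.

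The condition with one model $N^*\cap H(\theta)$ and one node of $X$ outside it is $N^*$-generic. It therefore forces the union of the sets $F$ to be uncountable. For each limit node $t\in T\setminus U$ whose proper prefixes lie in $U$, it is dense to put one of these prefixes into $F^-$. Apply $\PFA$.
\end{proof}

\begin{lemma}\label{L-split}
If $Y$ is unavoidable in an Aronszajn subtree $U$, then $Y$ is the union of two disjoint sets that are both unavoidable in some uncountable subtree of $U$.
\end{lemma}

\begin{proof}
Suppose not. Fix distinct $r_\alpha\in2^\omega$ for $\alpha<\omega_1$. For a finite string $\sigma$, call an uncountable subtree $V\subseteq U$ a \emph{$\sigma$-tree} if, for club many $\alpha$, $\sigma$ is a prefix of $r_\alpha$ whenever $Y\cap V$ has a node of length $\alpha$. Split $Y$ according to the bits of $r_{|y|}$. Our assumption shows that, for each $n$, every uncountable subtree includes a $\sigma$-tree with $|\sigma|=n$.

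If a $\sigma$-tree and a $\sigma'$-tree have uncountable intersection, then $\sigma$ and $\sigma'$ are comparable, as $Y$ is unavoidable. So Lemma~\ref{L-catch} assigns to a model $N$ and a node $t\in U\setminus N$ a real $r(t,N)$ such that, for each $n$ and almost all $M$, the node $t\res\delta_M$ lies in an $r(t,N)\res n$-tree from $M$. If $t\res\delta_N$ lies in a $\sigma$-tree from $N$, then $r(t,N)$ extends $\sigma$. Since $r(t,N)$ depends only on $t\res\delta_N$ and $N$, it belongs to every model $N_1\ni N$. It thus differs from $r_{\delta_{N_1}}$.

A condition consists of a finite $F\subseteq U$, a chain of models, and finitely many intervals $(\alpha,\gamma]$ that contain $\delta_N$ for none of its models $N$. For each of its models $N$ and $t\in F\setminus N$, we require $t\res\delta_N\notin Y$ and $r(t,N)\ne r_{\delta_N}$.

For properness, choose $n$ such that no $\sigma_t=r(t,N)\res n$, for $t\in F\setminus N$, is a prefix of $r_{\delta_{N_1}}$ for a model $N_1\supseteq N$ of $q$. Take $M$ such that each $t\res\delta_M$ lies in a $\sigma_t$-tree $V_t\in M$. Reflect $q$ to $q'\in M^*$ with a model $N'$ that contains all $V_t$ and satisfies $q'\cap N'=q\cap N$. We also require that no $\sigma_t$ is a prefix of $r_{\delta_{N''}}$ for a model $N''\supseteq N'$ of $q'$. For these models, $t\res\delta_{N''}\in V_t$. Hence $t\res\delta_{N''}\notin Y$, and $r(t,N'')$ extends $\sigma_t$. The intervals of $q$ outside $N$ lie above $\delta_N$. So $q\cup q'$ is a condition.

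Let $N=N^*\cap H(\theta)$. It contains a sequence of $\sigma_n$-trees with $|\sigma_n|=n$. As $r_{\delta_N}\notin N$, some $\sigma_n$ is not a prefix of $r_{\delta_N}$. A node of length $\delta_N$ in that tree, together with $N$, is a condition. It forces the union of the sets $F$ to be uncountable. The intervals make the set of all $\delta_N$ closed. So $\PFA$ gives an uncountable subtree that misses $Y$ on a club of levels, a contradiction.
\end{proof}

\begin{definition}
A \emph{template at $v$}, with a simple scheme $d$, is one of the following.
\begin{itemize}
\item[R:] A $d$-piece of kind R. Its \emph{outputs} are its limit points.
\item[A:] A $d$-piece of kind A whose block is the set of pairwise meets of an antichain of \emph{outputs}. No output $o$ is a limit point, and $h(x,o)$ is the $\inn$-entry of $x$ for each marked node or limit point $x<o$.
\item[W:] An uncountable chain $D$ of \emph{outputs} and a club $C$ such that every uncountable $C$-sparse subset of $D$ is a $d$-piece.
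\end{itemize}
\end{definition}

\begin{lemma}\label{L-templates}
Let $v\in T$ and $n\in\mathbb N$.
\begin{enumerate}
\item For countable $X$, all but countably many nodes of $T_v$ whose proper prefixes lie in $X$ are outputs of countably many templates at $v$ of kind R.
\item Every Aronszajn subtree of $\down T_v$ includes an $n$-rich template at $v$ of kind A, with its body and outputs.
\item All but countably many nodes on an uncountable branch through $v$ are outputs of finitely many templates at $v$ of kind W with this spine.
\end{enumerate}
Hence the sets of outputs of these templates form a dense family in $\down T_v$.
\end{lemma}

\begin{proof}
Relative to a node $r>v$, and for $r\le x<z$, call $z$ \emph{far from $x$} if $h(x,z)=\kappa\,h(r,z)$ for some type $\kappa$. The same \emph{coefficient} $\kappa$ then works for all extensions of $z$.

Let $B$ be meet-closed and above $r$. Suppose that, for each member or limit point $x$ of $B$, the next member in either direction is far from $x$. Suppose also that the letter, the type $\bp=h(r,s)$ and the coefficients are the same for all $s\in B$. Then $h(x,s)=\kappa\bp$ depends only on the coefficient $\kappa$ of $x$ in the direction of $s$. Colour the limit points that lie below members of $B$ by $\kappa\bp$. Since $\bp e_i=\bp$, equation (E1) holds, and (E2) holds for every colour that occurs. We construct such sets $B$.

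(1) For a limit node $b$ in question, Ramsey's theorem gives $r=u_0<u_1<\dots$ converging to $b$ with all $h(u_i,u_j)$ equal. Then $u_{m+1}$ is far from each $x\in[r,u_m]$. Divide the nodes $b$ into countably many classes $E$ according to $r$, the letter, and the length $\gamma$. Fix $\gamma_0<\gamma_1<\dots$ converging to $\gamma$, with $\gamma_0>|r|$.

Force with pairs $(F,m)$, where $F\subseteq E$ is finite and nonempty and its members differ before $\gamma_m$. For each pairwise meet $s$ of $F$, all meets above $s$ and all $b\res\gamma_m$ above $s$ must be far from $s$. An extension $(F',m')$ has $F'\supseteq F$, $m'\ge m$ and $F'\res\gamma_m=F\res\gamma_m$. Two conditions with the same $m$ and $F\res\gamma_m$ are compatible, so the forcing is $\sigma$-linked. Each $t\in T\setminus F$ of length $\gamma$ can be excluded by increasing $m$. Apply Martin's axiom to the finite support $\omega$-th power. It covers $E$ by countably many sets whose meets are far from each other, have finitely many predecessors, and have all their limit points in $E$.

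On each such set, colour a pair by the letter, the type $h(r,s)$ and the coefficients of its meet $s$, and apply (P1). The meets of an uncountable homogeneous set form a template. All but countably many members of the set are its limit points.

(2) Pass to an uncountable cone of the subtree $U$, with base $r>v$. If, for some $x$, uncountably many $z>x$ in $U$ are not far from $x$, replace $r$ by $x$ and $U$ by the subtree these nodes generate. For such $z$, the left ideal generated by $h(x,z)$ in the finite monoid of types strictly includes that generated by $h(r,z)$. So the process stops. There is then a club $C$ such that, in $U$, $z>x$ is far from $x\ge r$ whenever $C\cap(|x|,|z|]\ne\emptyset$.

Lemma~\ref{L-thin} gives an uncountable $C$-sparse meet-closed set $B_0$. By (P2), pass to a set $B_1\subseteq B_0$, the meets of an uncountable antichain, on which the letter, $h(r,s)$ and the coefficients are constant. Choose an uncountable subtree $U'\subseteq\down B_1$ that minimises the set $L$ of colours occurring at stationarily many of its levels. Each colour in $L$ is unavoidable in $U'$. By Lemma~\ref{L-split}, after shrinking $U'$, each is a union of $n$ disjoint unavoidable sets. On a club $C'$ of levels, all nodes of $U'$ are limit points with colours in $L$. Apply Lemma~\ref{L-thin} to $U'$, $B_1\cap U'$ and $C'$. The resulting antichain is the set of outputs of a template.

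(3) Obtain $r$ and $C$ for the branch as in (2). Divide its nodes above $r$ according to letter, direction, $h(r,x)$ and coefficient. For each uncountable class $D$, shrink $C$ so that only colours that occur stationarily often occur at lengths in $C$. Then $(D,C)$ is a template.

For density, let a subtree be uncountable. If it has an uncountable level, apply (1) to the least one. Otherwise (2) or (3) applies.
\end{proof}

\subsection{Covering}

\emph{In this subsection, fix $k$, $n$, and for every $v\in T$ a labelling $\lambda_v$ of $T_v$. Pieces at $v$ refer to $\lambda_v$, and templates of kind A are $n$-rich.}

Let $N$ be a model and $v\in N$. A node $b>v$ is an \emph{$N$-ladder} if its proper prefixes lie in $N$ but in no countable member of $N$, and $b$ is on no uncountable branch that belongs to $N$. Then $b\notin N$ and its rank is $\delta_N$. Conversely, a top of rank $\delta_N$ of a piece from $N$ is an $N$-ladder, because a piece has at most one top on each branch.

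We read off a ladder scheme along $b$. By Ramsey's theorem, choose \emph{checkpoints} $v<u_0<u_1<\dots$ converging to $b$, with $h(v,u_m)=\bp$ and $h(u_m,u_{m'})=\be$ for $m<m'$. Almost every $M$ contains a template with an output $o\le b$ outside $M$. For kind W, Lemma~\ref{L-templates}(3) lets us take for $o$ the node where $b$ leaves the spine. We have $o\neq b$, since $b$ is an $N$-ladder and an output of kind A is determined by a proper prefix.

The marked nodes of the template (the outputs, for kind W) are cofinal in the part of $b$ inside $M$. The type $\bx_\sm=h(u_0,s)$ is eventually constant along them. Let $\by=h(o,u_m)$ for large $m$. These types, and the scheme of the template apart from its root entry, are the same for almost all $M$. Cutting the template down to a cone above $u_{m+1}$ yields the following.
\begin{itemize}
\item[($*$)] For each $m$, almost every $M$ contains a template at $u_m$ with this scheme and root entry $\bx_\sm$. It has an output $o<b$, $o\notin M$, with $h(o,u_{m'})=\by$ for large $m'$.
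\end{itemize}

Now divide the $N$-ladders above $v$ according to these data, their letter, and $u_0$. Colour a pair with meet $s$ by $(\bx_\sfk,\by_0,\by_1)$. Here $\bx_\sfk=h(u_0,s)$, and $\by_i$ is the type from $s$ to the late checkpoints of the ladder through $si$. This colouring is locally constant on the space of checkpoint sequences, a subspace of $(N\cap T)^\omega$. By (P1), we obtain countably many homogeneous \emph{classes}. We may assume that each is a singleton or uncountable.

The \emph{recipe} of $b$ consists of $\bp$, $\be$, the data in ($*$), the letter of $b$, and, if its class is uncountable, the colour of the class. There are finitely many recipes. A recipe defines a ladder scheme $d$, which has forks iff the class is uncountable. Its $\inn$-entries are those of the template, and its top letter is that of $b$. The remaining entries are
\[
d(\rt,j)=\bp\bx_j,\qquad d((\sfk,i),j)=\by_i\bx_j,\qquad d(\iota,j)=g(\iota)\by\bx_j .
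\]
In the last case $\iota$ is a source within the template, and $g(\iota)$ is the type from such a node to an output. This is $d(\iota,\inn)$ if that entry exists and the kind is W or A. It is $e_i^\omega$ for $\iota=(\sm,i)$ in kind R, and the empty type otherwise. Equations (E1) and (E2) follow from those of the template and from
\[
\be\bx_j=\bx_j,\qquad \bx_\sm\,g(\sm,i)\,\by=\bx_\sfk\by_i=\be .
\]

For each $v$ and each recipe, consider the set of models $N$ for which some $N$-ladder above $v$ has this recipe. By diagonal intersection, there is a club $\cE$ of models such that no $N\in\cE$ with $v\in N$ belongs to a nonstationary one among these sets.

We now define the main forcing. A \emph{draft at $v$} is a branch through $v$, a simple piece at $v$ of kind R, or a finite approximation to a ladder piece for some recipe. Such an approximation has a finite set of nodes called \emph{joints}. The least joint $u$ satisfies $h(v,u)=\bp$, and each other joint arises from a lower one. Each joint $u$ carries one of the following.
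\begin{itemize}
\item A \emph{fork} $s$ with $h(u,s)=\bx_\sfk$, and two joints $u^i\ge si$ with $h(s,u^i)=\by_i$.
\item A \emph{template} at $u$ as in the recipe, with finitely many \emph{decided} outputs. A decided output $o$ is either \emph{closed} or \emph{continued} to a joint $u'$ with $h(o,u')=\by$. In kind W, all continued outputs and possibly some closed ones have a value $\beta(o)$, and these values witness $C$-sparseness.
\item A \emph{promise} $(N,b)$, where $b$ is an $N$-ladder with this recipe and $u$ is one of its checkpoints.
\end{itemize}
Two promised nodes of one draft that have the same model must meet in a fork of the draft.

A \emph{condition} consists of finitely many drafts at distinct nodes and a chain of models from $\cE$ that includes the models of all promises. Every model $M$ of the chain must satisfy the following.
\begin{itemize}
\item[(C1)] If $v\in M$, then the branch, simple piece, or least joint of the draft at $v$ is in $M$. If a joint is in $M$, then so is its fork with both joints, or its template. If a continued output is in $M$, then so is its joint. If $\beta(o)<\delta_M$, then $o\in M$.
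\item[(C2)] If the joint of a promise $(N,b)$ is in $M$, then $N\subseteq M$.
\end{itemize}
An extension may add models, drafts and decided outputs. It may also replace a promise by further forks and templates, provided the promise reappears at a higher joint.

A promise $(N,b)$ at $u$ can always be \emph{advanced}. Take $M$ as in ($*$) containing the $\delta_{N_0}$ of the models below $N$. Put the template at $u$, continue $o$ to a checkpoint of $b$, and move the promise there. For kind W, choose $\beta(o)<\delta_M$ above those $\delta_{N_0}$, noting that $\delta_M\in C$. All new objects are in $N$, and no lower model contains $u$. So (C1) and (C2) persist.

\begin{lemma}\label{L-proper}
This forcing is proper.
\end{lemma}

\begin{proof}
Let $q$, $N$ and $\cD$ be as usual. By (C1), the joints and decided outputs in $N$ form initial parts of the drafts at nodes of $N$. By (C2), a promise $(N_0,b)$ at a joint in $N$ is of one of three types.
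\begin{itemize}
\item[(i)] $b\in N$. Then the promise is part of $q\cap N$.
\item[(ii)] $N_0=N$.
\item[(iii)] $N_0\in N$ and $b\notin N$. The class of $b$ belongs to $N$, so it is uncountable.
\end{itemize}
Advance all promises of type (ii), using one and the same $M=M^*\cap H_0$. The result $\tilde q$ is in $\cD$. Reflect it to some $q'\in\cD\cap M^*$ as follows. The condition $q'$ has a model $N'$ containing the templates just used. It arises from a condition whose part in $N'$ is $q\cap N$ by advancing the promises with model $N'$ through these same templates. At the joint $u_m$ of a promise $(N_0,b)$ of type (iii), it has a promise $(N_0,b')$, where $b'$ is in the class of $b$ and has the same checkpoints $u_0,\dots,u_{m+1}$.

We amalgamate $\tilde q$ and $q'$. At a joint of type (ii), the template now has two continued outputs, $o'\in N'$ from $q'$ and $o\notin M$ from $\tilde q$. For kind W, we reset $\beta(o)$ to an ordinal below $\delta_M$ that exceeds $|o'|$ and the $\delta_{N''}$ of all models of $q'$.

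At a joint $u_m$ of type (iii), we have $b'\neq b$ because $b'\in N$. Insert the fork $s=b\wedge b'$ and move the two promises to late checkpoints. Since $u_{m+1}\le s$, we have $h(u_m,s)=h(u_0,s)=\bx_\sfk$. The fork and its joints lie in $N_0$.

Everything else is united. Outputs decided only in $q$ lie outside $N$ and have $\beta\ge\delta_N$, while those decided only in $q'$ lie in $N$. So there is no clash, and sparseness persists.

It remains to check (C1) and (C2). The models that include $N$ contain all of $q'$. A part that comes only from $\tilde q$ lies above a node outside $N$, or above one of the outputs $o\notin M$. So its joints and outputs are in no model of $q'$. The templates at joints of type (ii) are in $N'$, and these joints are in no lower model. A model that contains a joint of type (iii) includes its $N_0$, hence contains the new fork. Finally, take promises with the same model, one from $q$ and one from $q'$. They either started at the same joint and meet in a new fork, or started at different joints and meet in an old one. Thus we have a common extension of $q$ and $q'$.
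\end{proof}

A \emph{region at $v$} is a convex set with least element $v$ that contains its limit points. Its \emph{exits} are the minimal nodes of $T_v$ outside it, and they are successor nodes. Bodies of pieces are regions.

A filter that meets $\aleph_1$ suitable dense sets yields an $n$-rich piece $P_v$ at every $v$. We ensure that each $v$ has a draft and that each promise is advanced infinitely often. We also ensure that each template of kind W has arbitrarily long outputs with a value $\beta$; for this, add closed outputs beyond all models. In an approximation to a ladder piece, we mark the forks, the blocks of templates of kinds R and A, and the outputs with a value $\beta$. The edges then have the types given by the recipe.

For $t\ge v$, it is dense to decide whether $t$ is in the body of $P_v$ and, if not, which exit lies below $t$. Indeed, follow $t$ through the draft. If it reaches a promise $(N,b)$, then either $b\le t$, or we advance the promise beyond $b\wedge t$. In the last template that $t$ enters, at most one output affects where $t$ leaves the body, and we close it if it is undecided. Consequently the tops of $P_v$ are exactly the promised nodes. Different models of the filter have different $\delta_N$, and a node promised with $N$ has rank $\delta_N$. So (T) holds.

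\begin{proposition}\label{P-realise}
Let $N\in\cE$ and $v\in N$. The scheme of the recipe of any $N$-ladder above $v$ is the scheme of a large $n$-rich piece at $v$.
\end{proposition}

\begin{proof}
By the choice of $\cE$, we may assume $N=N^*\cap H(\theta)$, where $N^*$ contains the forcing. Let $q$ consist of $N$ and a draft at $v$ with the single joint $u_0$ and promise $(N,b)$. If the recipe has forks, add a second such model $N_2\ni N$, and take $b$ from its class outside $N_2$.

Since $q$ is generic for these models, it forces $\delta_N\in\dot S$. Here $\dot S$ names the set of ordinals that are the rank of a top of $P_v$ or, with forks, of uncountably many tops. As $\dot S\in N^*$, the condition $q$ forces that $\dot S$ is stationary. Apply $\PFA^+$ below $q$. Include the $\aleph_1$ dense sets that produce the required promises for every $\alpha$ forced into $\dot S$.
\end{proof}

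\begin{theorem}\label{T-cover}
For each $v$, let $\cV_v$ be a finite family of regions at $v$. There are $n$-rich pieces $P_v$ at $v$, with schemes in $\Spec_k(T_v,\lambda_v)$, such that the following holds. Let $v_0<v_1<\dots$, where each $v_{i+1}$ is an exit of the body of $P_{v_i}$ or of a member of $\cV_{v_i}$, but never twice in a row the latter. Then the sequence has no upper bound in $T$.
\end{theorem}

\begin{proof}
The schemes are in the spectra by Proposition~\ref{P-realise}. Fix $v_0\le t$ and a condition. Follow all such sequences from $v_0$ towards $t$, deciding the exits as above.

Suppose we need $P_v$ and $v$ has no draft yet. If no model contains $v$, use a branch through $t$. Otherwise let $N$ be the least model containing $v$. If $t\in N$, use a branch through $t$ that belongs to $N$. If not, let $b$ be the least prefix of $t$ outside $N$. There are three cases.
\begin{itemize}
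\item If $b$ is on an uncountable branch from $N$, use this branch.
\item If its proper prefixes lie in a countable member of $N$, use a piece from $N$ of kind R with limit point $b$, by Lemma~\ref{L-templates}(1).
\item Otherwise $b$ is an $N$-ladder. Start a draft with the promise $(N,b)$.
\end{itemize}
In each case $b$ is in the body, so the sequence leaves $N$ for good.

We add no models. Each use of a piece $P_v$ therefore involves one of the finitely many original drafts, leaves one of the finitely many models, or ends the sequence. The sequences have bounded length and branch finitely. So a finite extension decides them all, and we add this dense set to our list.
\end{proof}

With all $\cV_v$ empty, we obtain a \emph{decomposition}. This is a partition of $T$ into bodies of pieces, called \emph{summands}, such that every node lies above only finitely many roots of summands.

\subsection{Spectra}

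The next result plays the role of Ramsey's theorem.

\begin{proposition}\label{P-ramsey}
Let $d\in\Spec_k(T_v,\lambda)$. Then $\sub(d)\subseteq\Spec_k(T_v,\lambda)$. For every finer labelling, every $k'\ge k$ and every $n$, there is a large $n$-rich piece at $v$ whose $k'$-scheme has the reduct $d$.
\end{proposition}

\begin{proof}
Let $P_0$ be a large $d$-piece. We may assume that it is not a branch and that the finer labelling records it. If $P_0$ is simple, apply Lemma~\ref{L-templates}(1) or (2) within its body, and then Lemma~\ref{L-inside}.

Let $P_0$ be a ladder piece. Choose $N\in\cE$ containing $P_0$ such that $\delta_N$ is the rank of a top $b$, or of uncountably many tops if $d$ has forks. In the latter case, take $b$ in an uncountable class. Without forks, the class of $b$ consists of tops of rank $\delta_N$, so it is a singleton. Proposition~\ref{P-realise} gives a large piece. Its marked nodes have letters that occur below $b$, and its tops have the letter of $b$. By Lemma~\ref{L-inside}, its reduct is $d$.

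Now consider $\sub(d)$. Branch types are covered by Lemma~\ref{L-large}, and (a) is witnessed by a main block. The scheme in (d) is witnessed by the meets of uncountably many tops of one rank that meet pairwise in forks. For (c), label one top of each rank. For (b), label the limit points of colour $a$ in one block. In both cases, for stationarily many $N$, the labelled $N$-ladders form a nonempty countable set. Apply Proposition~\ref{P-realise} and Lemma~\ref{L-inside} as before.
\end{proof}

\begin{lemma}\label{L-relabel}
Given $k$, $\ell$ and a function $f$, one can compute $K$ and a map that sends $\Spec_K(T_v,\rho)$ to $\Spec_k(T_v,\lambda)$ whenever $\lambda(x)=f(h_\ell(v,x),\rho(x))$ for all $x\in T_v$, with $h_\ell$ referring to $\rho$.
\end{lemma}

\begin{proof}
For large $K$, the $k$-type of $[x,y)$ under $\lambda$ is determined by $h_\ell(v,x)$ and the $K$-type of $[x,y)$ under $\rho$, compatibly with products. In a piece, $h_\ell(v,x)$ depends only on the sort of $x$. So a large piece for $\rho$ is one for $\lambda$, with a computable scheme. Every scheme in $\Spec_k(T_v,\lambda)$ arises in this way, by Proposition~\ref{P-ramsey} and Lemma~\ref{L-large}(1).
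\end{proof}

\begin{lemma}\label{L-splice}
Let $Y\subseteq T_v$ be an antichain. If two labellings agree outside the cones $T_y$, $y\in Y$, and have the same $k$-spectra at each $y\in Y$, then they have the same $k$-spectrum at $v$.
\end{lemma}

\begin{proof}
The claim is clear for branches, and the spectrum at $y$ determines the letter of $y$. For any other scheme $d$ in the first spectrum, Proposition~\ref{P-ramsey} gives a large piece whose letters also tell which nodes lie in the cones. If no marked node does, the body meets the cones only in $Y$, and the piece works for the second labelling. Otherwise all main nodes lie in the cones. By Lemma~\ref{L-large}(2), we then have $d\in h(v,y)\cdot\Spec_k(y)$ for some $y\in Y$.
\end{proof}

\section{The theory of trees of size $\aleph_1$ is decidable}

\subsection{Automata}

An \emph{automaton} $\cA=(Q,\pi,k,\cR,\cI)$ over $\Sigma$ consists of a finite set $Q$, a map $\pi:Q\to\Sigma$, a number $k$, and two families $\cI\subseteq\cR$ of sets of $k$-schemes over $Q$. Each set in $\cR$ contains the type of a branch. A \emph{run} on a $\Sigma$-labelled tree is a labelling $\rho:T\to Q$ such that $\pi\circ\rho$ is the input, $\Spec_k(T_x,\rho)\in\cR$ for all $x$, and $\Spec_k(T,\rho)\in\cI$. The automaton \emph{accepts} the trees on which it has a run.

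Automata are effectively closed under projection and, by Lemma~\ref{L-relabel}, under intersection. The work lies in complementation. We describe acceptance by a game, and first show that automata can recognise when the opponent wins such a game.

Fix a finite set $\Theta$ of \emph{states} with priorities, a number $K'$, and for each $\tau\in\Theta$ a family $\Phi_\tau$ of sets of $K'$-schemes. Positions are pairs $(v,\tau)\in T\times\Theta$. A position $(w,\tau')$ is \emph{above $v$} if $w>v$ is a successor node. We regard a set $Z$ of positions above $v$ as a labelling of $T_v$ that extends the input, each position being recorded at the parent of its node. At $(v,\tau)$, Adam chooses such a set $Z$ with $\Spec_{K'}(T_v,Z)\notin\Phi_\tau$. Eve then chooses a position above $v$ that is not in $Z$. She wins an infinite play if it satisfies the parity condition.

\begin{proposition}\label{P-game}
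For $\tau_0\in\Theta$, one can compute an automaton accepting the trees on which Adam wins from $(\varepsilon,\tau_0)$.
\end{proposition}

\begin{proof}
We code a winning strategy by a finite labelling. Well-order Adam's winning positions by signature, breaking ties arbitrarily. For each of them, say $\omega=(v,\tau)$, let $Z_\omega$ be a move that forces a $\prec_\tau$-step.

At a node $x$, call winning positions $(v,\tau)$ and $(v',\tau)$ with $v,v'\le x$ \emph{equivalent} if their moves have the same spectrum at $x$. The least member of each class is its \emph{leader} at $x$. The number of leaders at a node is bounded by a computable $m$.

A \emph{thread} starts at a node $x$ with a leader $\omega$ as its owner. At each later node, it replaces its owner by the leader of the owner's class. Owners only decrease, so they are eventually constant below each limit node. The thread defines a labelling $Z_{x,\omega}$ of $T_x$, which at each node copies the move of the current owner. We claim that
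\[
\Spec_{K'}(T_x,Z_{x,\omega})=\Spec_{K'}(T_x,Z_\omega).
\]
This follows by induction on $\omega$, applying Lemma~\ref{L-splice} to the minimal nodes at which the owner changes.

For a winning position $(v,\tau)$, let $Z^*_{v,\tau}$ be the labelling of the thread that starts at $v$ with the leader of $(v,\tau)$. By the claim, it is a legal move. Every position outside it is outside the move of an owner whose signature is at most $\sig(v,\tau)$. So it forces a $\prec_\tau$-step, and these moves form a winning strategy.

Number the leaders at each node injectively by $1,\dots,m$. A position keeps its number as long as it remains a leader, also at limit nodes. Label each node $x$ with the following:
\begin{itemize}
\item the states $\tau$ for which $(x,\tau)$ is winning, each with the number of its leader;
\item for the number of each leader, the letter of its move at $x$;
\item for the number of each owner that arrives at $x$, the number of its leader at $x$.
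\end{itemize}
Along a path, the numbers of a thread form the unique sequence that starts correctly, follows these pointers, and is eventually constant below each limit. Hence the letter of $Z^*_{v,\tau}$ at $x$ is $\MSO$-definable from $[v,x)$ and the label of $x$.

The automaton guesses such a labelling and uses this definition, with a default value where it fails. It checks that $(\varepsilon,\tau_0)$ is declared winning. At each declared position it checks that $Z^*_{v,\tau}$ is a legal move, which is a condition on the spectrum by Lemma~\ref{L-relabel}. It also checks that this move leaves Eve only declared positions, and that no infinite play consistent with these moves satisfies the parity condition. Both are $\MSO$-properties of the branches through a node. Any labelling that passes the checks describes a winning strategy.
\end{proof}

\subsection{The acceptance game}

\emph{In this subsection, fix an automaton $\cA=(Q,\pi,k,\cR,\cI)$.}

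An \emph{annotation} labels each node $x$ by a member of $Q$ over the input letter and by three sets from $\cR$. These are a set $\Delta(x)$ and the values proposed for $\Delta(x0)$ and $\Delta(x1)$. The type $h_k$ refers to the component in $Q$. The \emph{true} annotation of a run has $\Delta(x)=\Spec_k(x)$ for all $x$.

Consider an annotated path that ends with a node or is a branch $c$. It is \emph{coherent} if the proposed values agree with the actual ones along it and if, for every $x$ on it,
\[
\Delta(x)=\bigcup_z h_k(x,z)\cdot\Delta(z)\qquad\bigl(\text{united with }\{h_k(x,c)\}\text{ for a branch}\bigr).
\]
Here $z$ ranges over the nodes off the path whose parent is on the path and is $\ge x$, and $\Delta(z)$ is the proposed value. Coherence implies $h_k(x,y)\Delta(y)\subseteq\Delta(x)$ for $x\le y$ on the path. By Lemma~\ref{L-large}(2), all paths of a true annotation are coherent.

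Let $K$ be large enough to express coherence and the other properties of annotated words used below, all of which concern $k$-types of segments. Let $K'$ be as in Lemma~\ref{L-lift}. The \emph{rays} of an annotated $K$-scheme $\hat d$ are its branch types and, for each sort, the type of the path from the root up to and including a node of that sort. The only ray of the type of a branch is this type itself. Every node in the body of a $\hat d$-piece lies on a path whose type is a ray. We call $\hat d$ \emph{valid for $\Delta$} if the following holds.
\begin{itemize}
\item[(V1)] Its rays are coherent and begin with the value $\Delta$.
\item[(V2)] For every $d'\in\sub(\hat d)$ that is not the type of a branch, the $k$-reduct of $(d')^\circ$ belongs to the value $\Delta(s)$ given by the letter of the main nodes $s$ of $d'$.
\end{itemize}
This is decidable. By Proposition~\ref{P-ramsey} and Lemma~\ref{L-large}, the scheme of a large piece at $v$ in a true annotation is valid for $\Delta(v)$.

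By \cite{McN66}, one can compute a deterministic parity automaton $\cP$ that accepts a sequence $(\Delta_i,x_i)_{i<\omega}$ of members of $\cR$ and $k$-types iff $x_ix_{i+1}\cdots\in\Delta_i$ for all $i$. A state $\tau\in\Theta$ consists of a set $\Delta\in\cR$, a \emph{phase} $0$ or $1$, and a state of $\cP$, which provides the priority. Let $\tau_\Delta$ be the state with set $\Delta$, phase $0$, and the initial state of $\cP$.

Given the state $\tau$ at $v$, an annotation assigns a \emph{successor state} to a node $w>v$. Its set is $\Delta(w)$, its phase is the opposite one, and $\cP$ has read $(\Delta,h_k(v,w))$. In phase $0$, the \emph{successors} of a piece are all children of nodes in its body. In phase $1$, only branches are used, and the successors are their exits.

Let $d$ be a $K'$-scheme for a labelling $Z$. A \emph{$\tau$-answer} to $d$ is a lift $\hat d$ that adds an annotation valid for $\Delta$, such that along its rays every successor, with its successor state, is recorded in $Z$. A spectrum belongs to $\Phi_\tau$ under the following condition.
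\begin{itemize}
\item In phase $0$, all its members have a $\tau$-answer, and every $c\in\Delta$ is the $k$-reduct of a $\tau$-answer to one of its members.
\item In phase $1$, the type of some branch in it has a $\tau$-answer.
\end{itemize}

\begin{lemma}\label{L-run-win}
If $\cA$ has a run on $T$, then Eve wins from $(\varepsilon,\tau_\Delta)$ for some $\Delta\in\cI$.
\end{lemma}

\begin{proof}
Take the true annotation and, by Theorem~\ref{T-cover}, a decomposition for it with $K$-schemes. Eve only moves to nodes with their successor states.

In phase $0$, suppose that $Z$ contains all these positions. Apply Proposition~\ref{P-ramsey} to the combination of $Z$ and the annotation. It provides an answer to each member of the spectrum of $Z$, and an answer with reduct $c$ for each $c\in\Delta(v)$. So $Z$ is not a legal move, and Eve can always respond.

In phase $1$, she selects a branch through $v$. If the summand of $v$ is a branch, she takes that one. Otherwise her branch passes through the least marked node of the summand above $v$, if there is one, and follows the spine if that node lies in a block of kind W. A legal move of Adam must omit some exit of this branch with its successor state, and she moves there.

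Let the nodes $v_i$ of an infinite play converge to $c$. If $c$ is a branch, then $h_k(v_i,c)\in\Delta(v_i)$ for all $i$, and Eve wins. Suppose that $c$ is a node. Then almost all $v_i$ lie in its summand, say a $\hat d$-piece at $w$. This summand is not a branch. Each late move of phase $1$ passes a marked node and leaves the spine, if there is one. So $c$ is a top or a limit point of a block of kind R or A, and $h_K(w,c)$ is a branch type of $\hat d$. Since $\hat d$ is in the spectrum at $w$, this is also the type of an actual branch. Hence $[w,c)$ is coherent as a branch. Again $h_k(v_i,c)\in\Delta(v_i)$ for large $i$, and therefore for all $i$.
\end{proof}

For the converse, we build a run from pieces. Call $c\in\Delta(x)$ a \emph{claim} at $x$. It \emph{passes} to $z$ if $c=h_k(x,z)\cdot c'$ for a claim $c'$ at $z$. It is \emph{fulfilled} if $c\in\Spec_k(x)$, and for this it suffices that $c'$ is fulfilled.

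\begin{lemma}\label{L-pass}
In a piece with a valid scheme, every claim at a node of the body passes to an exit or is fulfilled by a branch inside the body.
\end{lemma}

\begin{proof}
For a branch, this is coherence. Otherwise coherence passes the claim to an exit or to the child $si$ of a marked node $s$ that lies on an edge $[s,s')$. Suppose this edge is on a spine. By coherence of the spine, the claim is fulfilled, passes to an exit, or passes to such a child on an edge that leaves the spine.

So let the edge not be on a spine. The claim passes to a node that hangs off the edge above $s$, which is an exit, or to a child $s'i'$. In the latter case, (E1) provides a word $u$ that begins with the letter of $s'$ and the direction $1-i'$, such that $[s,s')u$ has the same $K$-type as $[s,s')$. In the longer word, the claim at the second position passes to a node that hangs off a position other than the first. The same is then true in $[s,s')$, and that node is an exit.
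\end{proof}

Suppose that at certain positions $(v,\tau)$ we have a supply of annotated large pieces valid for the set $\Delta$ of $\tau$. In phase $1$ it contains a branch. In phase $0$ it contains a piece with $k$-reduct $c$ for every $c\in\Delta$. Suppose also that their exits, with their successor states, are again such positions.

A \emph{campaign} from a position of phase $1$ is a finite number of layers of these pieces, each attached to the exits of the previous layer, beginning and ending with phase $1$. It treats the finitely many claims at its root in turn. Each claim is passed on by Lemma~\ref{L-pass} until its layer of phase $0$ is reached. If it is not yet fulfilled, we attach there a piece whose reduct is the claim that has arrived. Other exits receive arbitrary pieces from the supply. A campaign is a region, and it fulfils all claims at its root.

\begin{lemma}\label{L-assemble}
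Let an annotated tree be decomposed into summands. Suppose that the root has state $\tau_\Delta$ with $\Delta\in\cI$, that each exit has its successor state, and that each summand is valid for the set of its state. Suppose that $\cP$ accepts along every infinite chain of summands, and that every such chain contains infinitely many roots of campaigns. Then the annotation is the true annotation of a run.
\end{lemma}

\begin{proof}
By Lemma~\ref{L-pass}, every claim is fulfilled or reaches the root of a campaign. So $\Delta(x)\subseteq\Spec_k(x)$.

For the converse, note that $h_k(x,y)\Delta(y)\subseteq\Delta(x)$ for all $x\le y$, by (V1). A branch $c$ through $x$ either ends in one summand or passes infinitely many. By (V1) or by the definition of $\cP$, we have $h_k(y,c)\in\Delta(y)$ for some $y\ge x$ on it. Hence $h_k(x,c)\in\Delta(x)$.

Let $d\in\Spec_k(x)$ not be the type of a branch. By Proposition~\ref{P-ramsey}, it is the reduct of the $K$-scheme of a large piece $P$ for a labelling that records the annotation, all summands, and their roots. No non-root entry of $P$ contains the root of a summand. Otherwise, by (E1) and (E2), some limit point of $P$ would lie above infinitely many roots. So the marked nodes of $P$ lie in one summand. Regard this summand and $P$ as pieces at $\varepsilon$. Lemma~\ref{L-inside} and (V2) give $d^\circ\in\Delta(s)$ for the main nodes $s$ of $P$. Thus $d=h_k(x,s)\cdot d^\circ\in\Delta(x)$.
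\end{proof}

\begin{proposition}\label{P-accept}
$\cA$ accepts $T$ iff Eve wins from $(\varepsilon,\tau_\Delta)$ for some $\Delta\in\cI$.
\end{proposition}

\begin{proof}
One direction is Lemma~\ref{L-run-win}. For the other, take Eve's signatures. For each of her winning positions $(v,\tau)$, let $Z_{v,\tau}$ be the set of winning positions above $v$ that are reached by a $\prec_\tau$-step. This set is not a legal move for Adam, since Eve would have no such step in response. So its spectrum lies in $\Phi_\tau$.

Let $n$ bound the number of colours of $K$-schemes. By Proposition~\ref{P-ramsey} and Lemma~\ref{L-lift}, the answers provide a supply of annotated large pieces at $(v,\tau)$ whose exits lie in $Z_{v,\tau}$. Fix one campaign from each winning position of phase $1$, and let $\cV_v$ be the finite set of those at $v$. Let $\lambda_v$ combine the input and the sets $Z_{v,\tau}$ for all $\tau$. Apply Theorem~\ref{T-cover} with $K'$-schemes. For every winning $(v,\tau)$ of phase $0$, the scheme of $P_v$ has a $\tau$-answer. So Lemma~\ref{L-lift} annotates its body, again with exits in $Z_{v,\tau}$.

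Starting at $(\varepsilon,\tau_\Delta)$, attach the pieces $P_v$ and the campaigns in alternation. By Theorem~\ref{T-cover}, they exhaust $T$. Every step from a summand to an exit is a $\prec_\tau$-step, so $\cP$ accepts along infinite chains. Lemma~\ref{L-assemble} yields a run.
\end{proof}

Propositions~\ref{P-game} and~\ref{P-accept}, with closure under intersection, give

\begin{theorem}\label{T-complement}
Automata are effectively closed under complementation.
\end{theorem}

\subsection{Emptiness}

\begin{lemma}\label{L-exist}
Every scheme of a branch, simple scheme of kind R or A, and ladder scheme is the scheme of a large piece in some tree.
\end{lemma}

\begin{proof}
For branches this is trivial. Otherwise we first build an unlabelled skeleton. Main blocks with $\aleph_1$ outputs exist in each kind: the successor ordinals below $\omega_1$, the tree $2^{<\omega}$ with $\aleph_1$ limit points, and a template in any Aronszajn tree. For kinds W and A, colour the limit points by their length, using a partition of $\omega_1$ into stationary sets.

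For a ladder scheme without forks, attach copies of the block to the outputs, indexed by $\omega_1^{<\omega}$. For each limit $\delta<\omega_1$, choose an increasing sequence $\eta_\delta$ converging to $\delta$, and put a top on the path $\eta_\delta$. With forks, insert a fork after every output. Fix $E\subseteq2^\omega$ of size $\aleph_1$, and put tops on the paths that follow some $\eta_\delta$ in the main blocks and some member of $E$ at the forks. Then (T) holds. For club many $\delta$, these tops have rank $\delta$.

Finally, replace the initial path and all edges by countable words of the prescribed types, and give the limit points their letters.
\end{proof}

\begin{proposition}\label{P-empty}
It is decidable whether an automaton accepts some tree.
\end{proposition}

\begin{proof}
Consider the following finite parity game on $\Theta$. At a state with set $\Delta$, Eve chooses schemes from Lemma~\ref{L-exist} that are valid for $\Delta$. In phase $1$ she chooses the type of a branch. In phase $0$ she chooses one scheme with $k$-reduct $c$ for each $c\in\Delta$. Adam chooses a successor state that occurs along a ray of one of them.

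Suppose that $\cA$ accepts $T$. Eve then wins from some $\tau_\Delta$ with $\Delta\in\cI$. She keeps track of a winning position $(v,\tau)$ in $T$ and plays the answers for $Z_{v,\tau}$ from the proof of Proposition~\ref{P-accept}. Each state that Adam can choose occurs in a position of $Z_{v,\tau}$, which she takes as the next one.

Conversely, let her have a positional winning strategy from such a state. Lemma~\ref{L-exist} turns it into a supply of pieces. Attach single pieces of phase $0$ and campaigns in alternation, for $\omega$ steps. The union of the bodies is a tree of size at most $\aleph_1$, and Lemma~\ref{L-assemble} gives a run on it.
\end{proof}

\begin{theorem}\label{T-main}
Assume $\PFA^+$. The $\MSO$-theory of the class of all order trees of cardinality at most $\aleph_1$ is decidable. This remains true if the logic has a predicate for countability of sets.
\end{theorem}

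\begin{proof}
On trees, we may use set variables only, with the atomic formulas ``$X\cap Y\ne\emptyset$'' and ``$xi\le y$ for some $x\in X$, $y\in Y$''. Each of them states that some branch has an $\MSO$-property, so it is recognised by an automaton. A set $X$ is uncountable iff $\down X$ is. By Lemma~\ref{L-templates}, a subtree is uncountable iff it includes an uncountable branch or the body of a large simple piece. This is a condition on the spectrum at the root.

Closure under intersection, projection and complementation now translates every formula into an automaton, and Proposition~\ref{P-empty} decides satisfiability. By Lemma~\ref{L-code}, satisfiability in order trees reduces to this, since being an order tree is a first-order property of the interpreted structure.
\end{proof}

\begin{corollary}
Under $\PFA^+$, every $\MSO$-definable class of order trees of size at most $\aleph_1$ has a decidable $\MSO$-theory. Examples are the well-founded trees, the trees of height $\omega+1$, the trees without uncountable chains, and the linear orders of this size.
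\end{corollary}

\section{The theory of trees of size continuum is undecidable}

For completeness, we derive the matching negative statement from known results. It needs no forcing axiom.

\begin{proposition}\label{P-continuum}
If $\kappa\ge2^{\aleph_0}$, then the $\MSO$-theory of the order trees of size at most $\kappa$ is undecidable.
\end{proposition}

\begin{proof}
The infinitary iteration $2^{\le\omega}$ is characterised up to isomorphism by an $\MSO$-sentence. It is a rooted well-founded tree of height $\omega+1$ in which each node of finite height has two children and each branch through these nodes has exactly one node on top. A set that selects one child of each node orders the top level lexicographically. This interprets the real line, whose $\MSO$-theory is undecidable \cite{She75,GS82}.
\end{proof}

\begin{corollary}
If ZFC with a supercompact cardinal is consistent, then decidability of the $\MSO$-theory of order trees of size at most $\aleph_1$ is independent of ZFC.
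\end{corollary}

\section{Summary}

Table~\ref{tab} lists the status of the unrestricted $\MSO$-theory of several classes of trees, with $+$ for decidable and $-$ for undecidable. The algorithm of Theorem~\ref{T-main} does not depend on the set-theoretic universe. Only the proof of its correctness uses $\PFA^+$.

\begin{table}[h]
\centering
\begin{tabular}{l|c|c|l}
class & CH & $\PFA^+$ & reference\\\hline
countable trees & $+$ & $+$ & \cite{Rab69}\\
trees of height $\omega$ & $+$ & $+$ & \cite{She75}\\
ordinals below $\omega_2$ & $+$ & $+$ & \cite{Buc73}\\
trees of size at most $\aleph_1$ & $-$ & $+$ & Proposition~\ref{P-continuum}, Theorem~\ref{T-main}\\
trees of size at most $\aleph_2$ & $-$ & $-$ & Proposition~\ref{P-continuum}
\end{tabular}
\caption{Decidability of full monadic theories of trees}
\label{tab}
\end{table}

The strengthening of $\PFA$ to $\PFA^+$ is used only in Proposition~\ref{P-realise}. We do not know whether it can be avoided, nor whether the consistency of Theorem~\ref{T-main} needs large cardinals. We also leave open whether the theory of trees of size at most $\aleph_1$ can be decidable when the continuum exceeds $\aleph_2$.

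\begin{thebibliography}{99}
\bibitem{ARS85} U.~Abraham, M.~Rubin, and S.~Shelah. On the consistency of some partition theorems for continuous colorings, and the structure of $\aleph_1$-dense real order types. \emph{Ann.\ Pure Appl.\ Logic}, 29:123--206, 1985.
\bibitem{Bau84} J.E. Baumgartner. Applications of the proper forcing axiom. In \emph{Handbook of Set-Theoretic Topology}, pages 913--959. North-Holland, 1984.
\bibitem{BMR70} J.E. Baumgartner, J.~Malitz, and W.~Reinhardt. Embedding trees in the rationals. \emph{Proc.\ Nat.\ Acad.\ Sci.\ USA}, 67:1748--1753, 1970.
\bibitem{BCMP26} M.~Boja\'nczyk, A.~Casares, S.~Manthe, and P.~Parys. Automata for MSO over infinite trees with quantification over Borel sets of branches. arXiv:2611.10136.
\bibitem{Bor26} The Borel monadic theory of the binary tree is undecidable. Preprint, arXiv:2612.49160.
\bibitem{Buc73} J.R. B\"uchi. The monadic second order theory of $\omega_1$. In \emph{Decidable Theories II}, Lecture Notes in Math.\ vol.\ 328. Springer, 1973.
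\bibitem{EJ91} E.A. Emerson and C.S. Jutla. Tree automata, mu-calculus and determinacy. In \emph{FOCS'91}, pages 368--377, 1991.
\bibitem{GS79} Y.~Gurevich and S.~Shelah. Modest theory of short chains II. \emph{J.\ Symb.\ Logic}, 44:491--502, 1979.
\bibitem{GS82} Y.~Gurevich and S.~Shelah. Monadic theory of order and topology in ZFC. \emph{Ann.\ Math.\ Logic}, 23:179--198, 1982.
\bibitem{IM09} T.~Ishiu and J.T. Moore. Minimality of non $\sigma$-scattered orders. \emph{Fund.\ Math.}, 205:29--44, 2009.
\bibitem{KLMV08} B.~K\"onig, P.~Larson, J.T. Moore, and B.~Veli\v{c}kovi\'c. Bounding the consistency strength of a five element linear basis. \emph{Israel J.\ Math.}, 164:1--18, 2008.
\bibitem{Kus08} D.~Kuske. Compatibility of Shelah and Stupp's and Muchnik's iteration with fragments of monadic second order logic. In \emph{STACS 2008}, pages 467--478, 2008.
\bibitem{Man24} S.~Manthe. The Borel monadic theory of order is decidable. arXiv:2410.00887.
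\bibitem{McN66} R.~McNaughton. Testing and generating infinite sequences by a finite automaton. \emph{Information and Control}, 9:521--530, 1966.
\bibitem{Moo06} J.T. Moore. A five element basis for the uncountable linear orders. \emph{Annals of Mathematics}, 163:669--688, 2006.
\bibitem{Rab69} M.O. Rabin. Decidability of second-order theories and automata on infinite trees. \emph{Trans.\ Amer.\ Math.\ Soc.}, 141:1--35, 1969.
\bibitem{Sem84} A.L. Semenov. Decidability of monadic theories. In \emph{MFCS'84}, Lecture Notes in Comp.\ Science vol.\ 176, pages 162--175. Springer, 1984.
\bibitem{She75} S.~Shelah. The monadic theory of order. \emph{Annals of Mathematics}, 102:379--419, 1975.
\bibitem{Tod89} S.~Todor\v{c}evi\'c. \emph{Partition Problems in Topology}. Contemp.\ Math.\ vol.\ 84. Amer.\ Math.\ Soc., 1989.
\bibitem{Vel92} B.~Veli\v{c}kovi\'c. Forcing axioms and stationary sets. \emph{Adv.\ Math.}, 94:256--284, 1992.
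\bibitem{Wal02} I.~Walukiewicz. Monadic second-order logic on tree-like structures. \emph{Theoretical Computer Science}, 275:311--346, 2002.
\end{thebibliography}
\end{document}
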